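\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,hyperref}
\usepackage[OT2,T1]{fontenc}
\DeclareSymbolFont{cyrletters}{OT2}{wncyr}{m}{n}
\DeclareMathSymbol{\Sha}{\mathalpha}{cyrletters}{"58}
\numberwithin{equation}{section}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Disc}{Disc}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\HH}{H}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ct}{ct}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\renewcommand{\P}{\mathbb P}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\fm}{\mathfrak m}
\newcommand{\one}{\mathbf 1}
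\newcommand{\eps}{\varepsilon}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}

\begin{document}

\title[The Bartel--Lenstra conjecture]{The Bartel--Lenstra conjecture for the $3$-torsion of quadratic subfields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the mean size of the $3$-torsion in the class group of the quadratic subfield of cyclic quartic, dihedral, semidihedral and quaternion $2$-extensions of $\Q$, ordered by the product of the ramified primes. The answer confirms the prediction of Bartel and Lenstra for real subfields, and refutes it for imaginary subfields in every degree from $16$ onwards.
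\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A central question in arithmetic statistics is how the class group of a random number field is distributed. Cohen--Lenstra \cite{CL} and Cohen--Martinet \cite{CM} proposed an answer for fields ordered by discriminant. Their predictions agree with the mean $3$-torsion of quadratic fields, found by Davenport--Heilbronn \cite{DH}, and with the mean $2$-torsion of cubic fields, found by Bhargava \cite{Bha}. They are nevertheless wrong in degree four. Bartel and Lenstra \cite{BL} showed that the quadratic subfield of a cyclic quartic field has class number prime to $3$ with probability about $0.9914$, whereas the prediction is about $0.8402$. The reason is that individual subfields occur with positive probability.

To repair this they ordered fields $F$ by the product $c(F)$ of their ramified primes, and put forward a corrected conjecture \cite[Conj.~1.5]{BL}. As they point out, the theoretical evidence for it consisted of the Davenport--Heilbronn theorem and its extension by Datskovsky--Wright \cite{DW}, both of which concern quadratic extensions. In particular, it was left open whether the new ordering corrects even the first moment in the family that gave the counterexample. We prove that it does. Write $h_3(k)=\#\Cl(k)[3]$.

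\begin{theorem}\label{thm:C4}
Let $\mathcal C(B)$ be the set of cyclic quartic fields $F$ with $c(F)\leq B$, and let $k_F$ be the quadratic subfield of $F$. There exists $\delta>0$ such that
\[
\frac{1}{\#\mathcal C(B)}\sum_{F\in\mathcal C(B)}h_3(k_F)=\frac43+O\big((\log B)^{-\delta}\big).
\]
\end{theorem}

It follows that the class number of $k_F$ is prime to $3$ for a proportion at least $5/6=0.833\ldots$ of these fields.

\subsection{Larger Galois groups}
Theorem \ref{thm:C4} is a special case of a result about the following pairs $(G,A)$, where $A$ has index $2$ in $G$:
\begin{enumerate}
\item[(i)] $G$ has order $4$ or is non-abelian of order $8$, and $A$ is arbitrary;
\item[(ii)] $G$ is a dihedral, semidihedral or generalised quaternion $2$-group of order at least $16$, and $A$ is its cyclic subgroup of index $2$.
\end{enumerate}
We fix such a pair throughout the paper. We write $\#A=2^n$, and put $b=n$ if $G$ is cyclic and $b=n+1$ otherwise.

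A continuous surjection $\varphi:G_\Q\to G$ cuts out a field $F_\varphi$, and $A$ fixes a quadratic subfield $k_\varphi$. Let $\cF^+(B)$, respectively $\cF^-(B)$, be the set of $\varphi$ with $c(F_\varphi)\leq B$ and $\sqrt{-3}\notin F_\varphi$ for which $k_\varphi$ is real, respectively imaginary. We use the sign $-$ only when $G\setminus A$ contains an involution, that is, when $G$ is neither cyclic nor quaternion.

Apply \cite[Conj.~1.5]{BL} with base field $\Q$, the prime $3$, and the quotient of $\Q[G]$ given by the quadratic character with kernel $A$. It asserts that on $\cF^\pm(B)$ the $3$-part of $\Cl(k_\varphi)$ follows the Cohen--Lenstra law for real or imaginary quadratic fields. In particular, the mean of $h_3(k_\varphi)$ should tend to
\[
\fm^+=4/3,\qquad \fm^-=2 .
\]

\begin{theorem}\label{thm:main}
Let $\cF_*^\pm(B)$ be the set of $\varphi\in\cF^\pm(B)$ with $k_\varphi\neq\Q(i),\Q(\sqrt{-2})$. Then $\#\cF^\pm_*(B)\asymp B(\log B)^b$, and there exists $\delta>0$ such that
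\[
\frac{1}{\#\cF_*^\pm(B)}\sum_{\varphi\in\cF_*^\pm(B)}h_3(k_\varphi)=\fm^\pm+O\big((\log B)^{-\delta}\big).
\]
If the sign is $+$, or if $\#G\leq 8$, then the same holds for the full family $\cF^\pm(B)$.
\end{theorem}

In all the remaining cases the conjecture is false.

\begin{theorem}\label{thm:false}
Let $G$ be dihedral or semidihedral of order $2^{n+1}\geq16$. The number of $\varphi\in\cF^-(B)$ with $k_\varphi=\Q(i)$ is $\asymp B(\log B)^{2n-2}$. Moreover:
\begin{enumerate}
\item if $\#G=16$, then the mean of $h_3(k_\varphi)$ on $\cF^-(B)$ has limit superior less than $2$;
\item if $\#G\geq32$, then $k_\varphi=\Q(i)$ for $100\%$ of $\varphi\in\cF^-(B)$, and the mean of $h_3(k_\varphi)$ tends to $1$.
\end{enumerate}
\end{theorem}

In case (2) the conjecture fails even for the indicator function of the trivial group, so the failure does not depend on which unbounded test functions are admitted.

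\begin{remark}[Previous results]
Lemke Oliver--Wang--Wood \cite{LOWW} found the mean $3$-torsion for $2$-groups containing a transposition, with fields ordered by discriminant. In that ordering fixed subfields carry positive mass. In ours, a quadratic field of discriminant $D$ is weighted by roughly the number of divisors of $D$ or, for cyclic $G$, by the number of representations of $D$ as a sum of two squares. The closest earlier work is thus that of Koymans--Lemke Oliver--Sofos--Thorne \cite{KLST} on the mean $6$-torsion of quadratic fields. Their estimates should already give the mean for $G=(\Z/2\Z)^2$. To our knowledge the other cases are new.
\end{remark}

\begin{remark}[The square-root barrier]
Both weights call for the distribution of $h_3$ over the discriminants of size $X$ divisible by $d$, for all $d$ up to $X^{1/2}$. Bhargava--Taniguchi--Thorne \cite{BTT} reach $X^{1/2-\eps}$, and \cite{KLST} reaches $X^{1/2}(\log X)^{-5}$. In \cite{KLST} the remaining moduli are shown to contribute $O(X(\log\log X)^{7/2})$. This suffices for the divisor function, whose main term has size $X\log X$, but not for Theorem \ref{thm:C4}, where the main term has size $X$. We obtain a power saving in the whole range from the effective equidistribution theorem of Einsiedler--Margulis--Venkatesh \cite{EMV}. Counting by truncated Siegel transforms on homogeneous orbits goes back to Eskin--Margulis--Mozes \cite{EMM}. Homogeneous dynamics has also been used by Gamburd--Ghosh--Sarnak--Whang \cite{GGSW} to count soluble conics.
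\end{remark}

\begin{remark}[Cyclotomic subfields]
The mechanism behind Theorem \ref{thm:false} is known. Kl\"uners \cite{Klu} discovered that extensions with a fixed cyclotomic subfield can be unexpectedly numerous. Koymans--Pagano \cite{KP} showed that this persists for the product of the ramified primes, and conjectured the powers of $\log B$ that arise. Our contribution is to control the total over all the other subfields, with and without the weight $h_3$.
\end{remark}

\subsection{Open cases}
Our positive results concern one moment of one component of the class group; the full distribution remains open. For groups such as $\Z/8\Z$ or $(\Z/2\Z)^3$ the weight of $D$ is a fourfold Dirichlet convolution, and moduli up to $X^{1/2}$ are no longer enough.

\subsection{Structure of the paper}
In \S\ref{sec:lifts} we give an exact formula for the number of $G$-extensions with prescribed quadratic subfield and ramification, and deal with the cyclotomic subfields. In \S\ref{sec:level} we prove the level of distribution result. The three theorems are proved in \S\ref{sec:proof}.

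The letter $D$ always denotes the discriminant of a quadratic field, $\chi_D$ its character, and $D_0$ the odd part of $|D|$. We write $h_3(D)$ for $h_3(\Q(\sqrt D))$ and $\rk_4(D)$ for the $4$-rank of the narrow class group. The divisor function is $\tau$. Implied constants may depend on $G$ and $\eps$. The positive constants $\delta$ and $C$ depend at most on $G$ and may change from line to line.

\section{Lifts of quadratic characters}\label{sec:lifts}

\subsection{Duality recap}
Let $M$ be a finite $G_\Q$-module and $M'=\Hom(M,\overline\Q{}^\times)$. Choose subgroups $L_v\subseteq\HH^1(\Q_v,M)$, equal to the unramified subgroup for almost all $v$, and let $L_v^\perp$ be their annihilators under local duality. Denote the resulting Selmer groups by $\HH^1_L(M)$ and $\HH^1_{L^\perp}(M')$. We use three consequences of Poitou--Tate duality \cite[\S\S8.6--8.7]{NSW}. The group $\Sha^2(M)$ is dual to $\Sha^1(M')$; the sequence
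\begin{equation}\label{eq:PT}
\HH^1(\Q,M)\to\bigoplus_v\HH^1(\Q_v,M)/L_v\to\HH^1_{L^\perp}(M')^\vee
\end{equation}
is exact; and the Greenberg--Wiles formula holds:
\begin{equation}\label{eq:GW}
\frac{\#\HH^1_L(M)}{\#\HH^1_{L^\perp}(M')}=\frac{\#\HH^0(\Q,M)}{\#\HH^0(\Q,M')}\prod_v\frac{\#L_v}{\#\HH^0(\Q_v,M)}.
\end{equation}

\subsection{A formula for the number of lifts}
A \emph{lift} of $\chi_D$ is a continuous homomorphism $G_\Q\to G$, not necessarily surjective, whose projection to $G/A$ is $\chi_D$. Local lifts are defined in the same way. Let $M$ be the abelian group $A$, with $G_\Q$ acting through $\chi_D$ and conjugation. The obstruction to lifting lies in $\HH^2(\Q,M)$, and when it vanishes the lifts form a torsor under the group of $1$-cocycles with values in $M$.

There are two possibilities for $M$. Either $A$ is cyclic and $G\setminus A$ acts as multiplication by $t$, where $t=2^{n-1}-1$ for semidihedral $G$ and $t=-1$ otherwise; note that $t\equiv3\bmod4$. Or $G$ is dihedral of order $8$, and $G\setminus A$ swaps the factors of $A=(\Z/2\Z)^2$.

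Let $a_D$ be the multiplicative function, supported on the square-free integers prime to $2D$, with $a_D(p)=\#\HH^0(\Q_p,M')-1$. If $A$ is cyclic then
\begin{equation}\label{eq:aD}
a_D(p)=\begin{cases}\gcd(2^n,p-1)-1,&\chi_D(p)=1,\\ \gcd(2^n,tp-1)-1,&\chi_D(p)=-1.\end{cases}
\end{equation}
Otherwise these two values are $3$ and $1$. In all cases, for $p\nmid 2D$ we have
\begin{equation}\label{eq:alphabeta}
1\leq a_D(p)=\alpha(p)+\beta(p)\chi_D(p),
\end{equation}
where $\alpha(p)\geq1$ and $\beta(p)$ depend only on $p\bmod 2^n$, and $\alpha$ has mean value $n$ on the odd residue classes.

Let $\cY(D)$ be the finite group of $y\in\HH^1(\Q,M')$ that are unramified at every $p\nmid2D$ and have trivial localisation $y_p$ at every $p\mid D_0$. For such $y$ and $p\nmid 2D$ put
\[
a(y,p)=\begin{cases}a_D(p),&y_p=0,\\-1,&y_p\neq0.\end{cases}
\]

We impose one of two conditions $\nu\in\{\mathrm{ur},\mathrm{all}\}$ at the prime $2$: that the lift be unramified, or no condition. Accordingly, let $L_2$ be the unramified subgroup or the whole of $\HH^1(\Q_2,M)$. Put
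\[
\cY_\nu(D)=\{y\in\cY(D):y_\infty=0,\ y_2\in L_2^\perp\},\qquad
\kappa_\nu(D)=2^{n-1}\frac{\#\HH^1(\R,M)}{\#\HH^0(\R,M)}\frac{\#L_2}{\#\HH^0(\Q_2,M)},
\]
except that $\kappa_\nu(D)=0$ if there is no local lift at $\infty$, or none at $2$ satisfying $\nu$. Then $\kappa_\nu(D)$ depends only on the sign of $D$ and its class in $\Q_2^\times/\Q_2^{\times2}$, and $\kappa_{\rm all}\geq\kappa_{\rm ur}$. We have $\kappa_{\rm ur}(D)>0$ for all odd $D$ of a permitted sign.

For square-free $m$ prime to $2D$, let $R_\nu(D,m)$ be the number of lifts that satisfy $\nu$ and whose ramified primes outside $2D$ are exactly the primes dividing $m$. The next lemma is a form of Poisson summation in Galois cohomology, as developed by Alberts--O'Dorney \cite{AO}.

\begin{lemma}\label{lem:formula}
Suppose that $\chi_D$ has a lift. There is a character $e_\nu$ of $\cY_\nu(D)$ such that, for all $m$,
\[
R_\nu(D,m)=\frac{2\kappa_\nu(D)\tau(D_0)}{\#\HH^0(\Q,M')}\sum_{y\in\cY_\nu(D)}e_\nu(y)\prod_{p\mid m}a(y,p).
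\]
If $D_0>1$ then $\#\HH^0(\Q,M')=2$.
\end{lemma}

\begin{proof}
Both sides vanish if $\nu=\mathrm{ur}$ and $D$ is even, so we exclude this case. Fix a lift $\varphi_0$. Choose local lifts $\varphi_v$ that are unramified at all $p\nmid2D$, satisfy $\nu$ at $2$, and agree with $\varphi_0$ for almost all $v$. Let $x_v\in\HH^1(\Q_v,M)$ be the class of $\varphi_v/\varphi_0$, and put $e_\nu(y)=\exp(2\pi i\sum_v\langle x_v,y_v\rangle)$.

Take $L_v=\HH^1(\Q_v,M)$ for $v\mid mD_0\infty$, take $L_2$ as above, and take the unramified subgroup elsewhere. The dual Selmer group is
\[
\cY_m=\{y\in\cY_\nu(D):y_p=0\text{ for all }p\mid m\}.
\]
By \eqref{eq:PT}, a lift that satisfies $\nu$ and is unramified outside $2mD\infty$ exists if and only if $e_\nu$ is trivial on $\cY_m$. In that case there are $\#\HH^1_L(M)\cdot\#M/\#\HH^0(\Q,M)$ of them.

For odd $p$ we have $\#\HH^1(\Q_p,M)/\#\HH^0(\Q_p,M)=\#\HH^0(\Q_p,M')$. If $p\mid D_0$, then inertia acts on $M'$ through the non-trivial element of $G/A$, which has exactly two fixed points. Hence $\#\HH^0(\Q_p,M')=\#\HH^0(\Q,M')=2$. By \eqref{eq:GW} and orthogonality, the number of the lifts just described is therefore
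\[
\frac{2\kappa_\nu(D)\tau(D_0)}{\#\HH^0(\Q,M')}\prod_{p\mid m}\#\HH^0(\Q_p,M')\sum_{y\in\cY_m}e_\nu(y).
\]
M\"obius inversion in $m$ gives the result.
\end{proof}

\subsection{Properties of the dual group}
The term $y=0$ will give the main term. The other terms are governed by the local solubility of conics.

\begin{definition}
We call $D$ \emph{exceptional} if some non-principal character modulo $8$ takes the value $1$ at every prime dividing $D_0$. We let
\[
\cP(D,1)=\Big\{p\equiv1\bmod 2^{n+2}:\Big(\frac p{D_0}\Big)=1\Big\},\qquad
\cP(D,d)=\Big\{p\in\cP(D,1):\Big(\frac pd\Big)=-1\Big\},
\]
the latter for $d\mid D_0$ with $1<d<D_0$.
\end{definition}

\begin{proposition}\label{prop:Y}
Suppose that $D_0>1$.
\begin{enumerate}
\item We have $\#\cY(D)\ll2^{n\rk_4(D)}$.
\item If $D$ is not exceptional and $0\neq y\in\cY(D)$, then there is $d\mid D_0$ with $1<d<D_0$ such that $y_p\neq0$ for all $p\in\cP(D,d)$.
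\item If $n=1$ then $\cY_\nu(D)=0$.
\end{enumerate}
\end{proposition}

\begin{proof}
For $0\leq j\leq n$ the module $M'$ has a unique submodule $M'_j$ of order $2^j$. For $j\geq1$ and $y'\in\HH^1(\Q,M'_j)$, let $d(y')$ be the square-free integer representing the image of $y'$ in $\HH^1(\Q,M'_j/M'_{j-1})=\Q^\times/\Q^{\times2}$.

Let $1\leq j<n$ and $p\mid D_0$. The invariants of inertia at $p$ on $M'/M'_j$ are $M'_{j+1}/M'_j$. Hence, for both $K=\Q$ and $K=\Q_p$, the kernel of $\HH^1(K,M'_j)\to\HH^1(K,M')$ is generated by a single global class $\partial_j$. The class $d(\partial_j)$ is that of the extension $M'_{j+1}/M'_{j-1}$. If $A$ is cyclic, this module is $\Z/4\Z$ with action $\chi_{-4}\chi_D$, so $d(\partial_j)=-D$ modulo squares. Otherwise it is the permutation module of $\Q(\sqrt D)$, so $d(\partial_j)=D$ modulo squares. Put $\partial_n=0$.

Suppose that $y'\in\HH^1(\Q,M'_j)$ maps to an element of $\cY(D)$. At $p\nmid2D$ inertia acts trivially on $M'$, so $y'$ is unramified there. Thus
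\begin{equation}\label{eq:conic}
d(y')\mid 2D\quad\text{and}\quad d(y')\in\{1,d(\partial_j)\}\cdot\Q_p^{\times2}\ \text{ for all }p\mid D_0 .
\end{equation}
In particular the Hilbert symbols $(d(y'),\pm D)_p$ are trivial for all $p\mid D_0$, with a sign depending only on $A$. For either sign, the divisors of $2D$ with this property form, up to bounded index, the left or right kernel of the R\'edei matrix of $D$. By R\'edei's theorem \cite{Ste} there are $O(2^{\rk_4(D)})$ of them. If $d(y')=1$ then $y'$ comes from $M'_{j-1}$, so (1) follows by induction on $j$.

For (2), take $j$ minimal such that $y$ comes from some $y'\in\HH^1(\Q,M'_j)$. Then $d(y')\neq1$ for every choice of $y'$. Let $d$ be the odd part of $|d(y')|$. If $d=D_0$, then $j<n$ by \eqref{eq:conic}, and on replacing $y'$ by $y'+\partial_j$ we get $d=1$. If $d=1$, then $d(y')\in\{-1,2,-2\}$ is a unit at every $p\mid D_0$, hence a square there by \eqref{eq:conic}. This would make $D$ exceptional, so $1<d<D_0$. At $p\in\cP(D,d)$ the decomposition group acts trivially on $M'$, so $\HH^1(\Q_p,M'_j)\to\HH^1(\Q_p,M')$ is injective. Since $d(y')$ is not a square in $\Q_p$, we obtain $y_p\neq0$.

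In (3) we have $M'=\mu_2$. An element of $\cY_\nu(D)$ is positive and unramified at every prime, including $2$, so it is trivial.
\end{proof}

For a character $\psi$ modulo $8$ let $w_\psi(D)=\prod_{p\mid D_0}(1+\psi(p))$. Put $w=w_{\chi_{-4}}$ if $G$ is cyclic, and $w(D)=\tau(D_0)$ otherwise.

\begin{corollary}\label{cor:formula}
Suppose that $D_0>1$, and that $n=1$ or $D$ is not exceptional. Then, for some character $e_\nu$,
\[
R_\nu(D,m)=\kappa_\nu(D)w(D)\sum_{y\in\cY_\nu(D)}e_\nu(y)\prod_{p\mid m}a(y,p).
\]
\end{corollary}

\begin{proof}
Proposition \ref{prop:Y} gives $\Sha^1(M')=0$, so $\chi_D$ lifts if it lifts everywhere locally. At $p\nmid D$ there is an unramified lift. At $p\mid D_0$ we must choose $g\in G\setminus A$ and $a\in A$ with $aga^{-1}=g^p$. If $G\setminus A$ contains an involution, take it as $g$ and take $a=1$. If $G$ is quaternion, take $a=1$ for $p\equiv1\bmod4$ and $a$ of order $4$ otherwise. If $G$ is cyclic, a choice exists exactly when $p\equiv1\bmod4$. Thus either both sides vanish or Lemma \ref{lem:formula} applies with $\tau(D_0)=w(D)$.
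\end{proof}

Put $z(D)=\tau(D_0)2^{n\rk_4(D)}$. Since $|a(y,p)|\leq a_D(p)$, Lemma \ref{lem:formula} and Proposition \ref{prop:Y} show that for every $D$
\begin{equation}\label{eq:crude}
R_{\rm all}(D,m)\ll z(D)a_D(m).
\end{equation}
Call a lift \emph{degenerate} if it is not surjective, or if its field contains $\sqrt{-3}$. For cyclic $G$ there are no degenerate lifts.

\begin{lemma}\label{lem:degenerate}
Let $G$ be non-cyclic and $D\neq-3$. The number of degenerate lifts counted by $R_{\rm all}(D,m)$ is $O(z(D)\prod_{p\mid m}a'_D(p))$, where $0\leq a'_D(p)\leq a_D(p)$, and $a'_D(p)\leq a_D(p)-1$ for $p\in\cP(D,1)$.
\end{lemma}

\begin{proof}
The Frattini subgroup $A_1$ of $G$ has index $2$ in $A$. The projection of a degenerate lift to $G/A_1$ cuts out a subfield of $\Q(\sqrt D,\sqrt{-3})$, so inertia at any $p\nmid6D$ maps into $A_1$. The restriction of a lift to inertia at $p\nmid2D$ is a Frobenius-equivariant homomorphism to $M$, and there are $a_D(p)$ non-zero such homomorphisms. For $p\in\cP(D,1)$, only $2^{n-1}-1$ of these $2^n-1$ take values in $A_1$. Finally, two lifts with the same restrictions at all $p\nmid2D$ differ by a cocycle unramified outside $2D\infty$. By \eqref{eq:GW} and Proposition \ref{prop:Y} there are $O(z(D))$ such cocycles.
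\end{proof}

\subsection{The cyclotomic subfields}
Let $\cN(D)$ be the number of $\varphi\in\cF^\pm(B)$ with $k_\varphi=\Q(\sqrt D)$. There are three discriminants with $D_0=1$.

\begin{lemma}\label{lem:cyclotomic}
We have $\cN(8)\ll B(\log B)^{b-1}$. If $n\leq2$, the same bound holds for $\cN(-4)$ and $\cN(-8)$. If $n\geq3$ and $G$ is dihedral or semidihedral, then
\[
\cN(-4)\asymp B(\log B)^{2n-2},\qquad \cN(-8)\ll B(\log B)^{2n-3}.
\]
\end{lemma}

\begin{proof}
For these $D$ the function $a_D(p)$ is periodic in $p$. Let $\bar a_D$ be its mean. The Selberg--Delange method \cite[Ch.~II.5]{Ten} gives $\sum_{m\leq B}a_D(m)\asymp B(\log B)^{\bar a_D-1}$, and by \eqref{eq:crude} this bounds $\cN(D)$. If $n\leq2$ then $\bar a_D\leq2^n-1\leq b$.

Let $n\geq3$. By \eqref{eq:aD}, $\bar a_D$ is the mean of $\gcd(2^n,u-1)-1$, where $u$ runs over $(\Z/2^n\Z)^\times$ if $\chi_D(t)=1$ and over $\ker\chi_D$ otherwise. In the first case $\bar a_D=n$. In the second case one finds $\bar a_{-4}=2n-1$ and $\bar a_{\pm8}=2n-2$. Now $\chi_{-4}(t)=-1$ always, while $\chi_8(t)=-1$ only for $n=t=3$, when $2n-2=b$. This proves the upper bounds.

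For the lower bound, note that $\chi_{-4}$ lifts because $G\to G/A$ splits. We claim that $\cY_{\rm all}(-4)=0$. The module $M'$ is split by $E=\Q(\mu_{2^n})$, which has odd class number \cite[Thm.~10.4]{Was}. The restriction to $E$ of any $y\in\cY_{\rm all}(-4)$ is an unramified homomorphism to a $2$-group, so it vanishes. Thus $y$ is inflated from $\Gal(E/\Q)$. This group is the decomposition group at $2$ and $y_2=0$, so $y=0$. By Lemma \ref{lem:formula}, $R_{\rm all}(-4,m)$ is a positive constant times $a_{-4}(m)$. Sum this over $m\leq B/2$. By Lemma \ref{lem:degenerate} the degenerate lifts contribute a smaller power of $\log B$.
\end{proof}

\section{Cubic discriminants with a large divisor}\label{sec:level}

\subsection{Statement of Theorem \ref{thm:level}}
We say that a function $\theta$ on the discriminants of one sign has \emph{level} $q$ if $|\theta|\leq1$ and $\theta(D)$ depends only on the classes of $D$ in $\Q_p^\times/\Q_p^{\times2}$ for $p\mid2q$.

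\begin{theorem}\label{thm:level}
There are absolute constants $C,\delta>0$ such that, for all $X\geq2$, all $\theta$ of level $q$ and all intervals $I_d\subseteq\pm[X,2X]$, we have
\[
\sum_{d\leq2\sqrt X}\mu^2(2d)\Big|\sum_{D\in I_d,\ d\mid D}(h_3(D)-\fm^\pm)\theta(D)\Big|\ll q^CX^{1-\delta}.
\]
\end{theorem}

\begin{corollary}\label{cor:weighted}
For any character $\psi$ modulo $8$, any $\theta$ of level $q$ and any interval $I\subseteq\pm[X,2X]$, we have
\[
\sum_{D\in I}(h_3(D)-\fm^\pm)\theta(D)w_\psi(D)\ll q^CX^{1-\delta}.
\]
\end{corollary}

\begin{proof}
Split the sum according to the class of $D$ in $\Q_2^\times/\Q_2^{\times2}$, which determines $D/D_0$ and $\psi(D_0)$. For $D_0>1$ we have $w_\psi(D)=(1+\psi(D_0))\sum_{d\mid D_0,\,d^2<D_0}\psi(d)$. Now apply Theorem \ref{thm:level}.
\end{proof}

\subsection{Lattices of binary cubic forms}
Let $V\cong\Z^4$ be the lattice of integral binary cubic forms $f=f_0x^3+f_1x^2y+f_2xy^2+f_3y^3$, with Euclidean norm $|f|$ and content $\ct(f)$. The groups $H=\SL_2(\R)$ and $\Gamma=\SL_2(\Z)$ act by substitution, and we give $H/\Gamma$ volume $1$. For square-free $d$ and $\ell\in\P^1(\Z/d\Z)$, viewed as a linear form, put
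\[
\Lambda_\ell=\ell^2(\Z x+\Z y)+dV,\qquad \rho_d(f)=\#\{\ell\in\P^1(\Z/d\Z):f\in\Lambda_\ell\}.
\]
The lattices $\Lambda_\ell$ have index $d^2$ in $V$ and are permuted transitively by $\Gamma$. The mean value of $\rho_d$ is $\bar\rho_d=\#\P^1(\Z/d\Z)/d^2$. If $f$ is primitive, then $\rho_d(f)$ is the indicator function of $d\mid\Disc f$. Whenever $\Disc f\neq0$ we have
\begin{equation}\label{eq:rho}
\sum_d\mu^2(d)\rho_d(f)\leq\tau(|\Disc f|)\ct(f).
\end{equation}

Write $\lambda_1\leq\dots\leq\lambda_4$ for successive minima, and let $\cX=\SL_4(\R)/\SL_4(\Z)$ be the space of unimodular lattices in $V\otimes\R$. By Minkowski's second theorem,
\begin{equation}\label{eq:points}
\#\{v\in\Lambda:|v|\leq R\}\ll(1+R)^4\lambda_1(\Lambda)^{-3}\qquad(\Lambda\in\cX).
\end{equation}
We call a probability measure $\mu$ on $\cX$ a \emph{Siegel measure} if
\[
\int_\cX\sum_{0\neq v\in\Lambda}\phi(v)\,\mathrm d\mu(\Lambda)=\int_{\R^4}\phi(v)\,\mathrm dv
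\]
for all measurable $\phi\geq0$. For such a measure, $\mu(\lambda_1\leq\eta)\ll\eta^4$.

The group $H\subset\SL_4(\R)$ is connected and semisimple, has no compact factors, and has finite centraliser. Therefore \cite[Thm.~1.3]{EMV} gives $\delta_0,\mathcal V_0>0$ and a Sobolev norm $\mathcal S$ with the following property. For each closed orbit $H\Lambda$ of finite volume and each $\mathcal V\geq\mathcal V_0$, there is a group $H\subseteq S\subseteq\SL_4(\R)$ such that $S\Lambda$ is closed of volume at most $\mathcal V$ and
\begin{equation}\label{eq:EMV}
\Big|\int_{H\Lambda}F-\int_{S\Lambda}F\Big|\leq\mathcal V^{-\delta_0}\mathcal S(F)\qquad(F\in C_c^\infty(\cX)).
\end{equation}
Both integrals are against invariant probability measures. The norm $\mathcal S$ involves a fixed number of Lie derivatives, weighted by a function of size at most $\lambda_1^{-O(1)}$.

\begin{lemma}\label{lem:equi}
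Let $NV\subseteq L\subseteq V$ be a lattice, and let $d$ be square-free and prime to $N$, with $d/N^{16}$ sufficiently large. Let $\Lambda\in\cX$ be the rescaling of $L\cap\Lambda_\ell$, where $\ell\in\P^1(\Z/d\Z)$. Then there is a Siegel measure $\mu$ such that
\[
\int_{H\Lambda}F=\int_\cX F\,\mathrm d\mu+O\big((N^{16}/d)^{\delta_0}\mathcal S(F)\big)\qquad(F\in C_c^\infty(\cX)).
\]
\end{lemma}

\begin{proof}
The orbit $H\Lambda$ is closed of finite volume, since a subgroup of finite index in $\Gamma$ fixes $\Lambda$. To bound the volume from below we may take $\ell=x$. If $h\in H$ fixes $\Lambda_\ell$, then $h$ has rational entries, because $\SL_2\to\SL_4$ is a closed embedding over $\Q$. The forms $h(x^3)$ and $h(dy^3)$ are integral and $d$ is square-free, so $h\in\Gamma$. Thus the stabiliser of $\Lambda_\ell$ in $H$ has covolume $\#\P^1(\Z/d\Z)\geq d$. The stabiliser of $\Lambda$ permutes the lattices between $L\cap\Lambda_\ell$ and $N^{-1}(L\cap\Lambda_\ell)$. There are at most $N^{16}$ of these, and one of them is $\Lambda_\ell$. Hence $H\Lambda$ has volume $\gg d/N^{16}$.

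Apply \eqref{eq:EMV} with $\mathcal V$ a small multiple of $d/N^{16}$. Then $\dim S>3$. As a representation of $H$, the Lie algebra $\mathfrak{sl}_4$ is a sum of irreducibles of dimensions $3,5,7$. The Lie algebra of $S$ acts absolutely irreducibly on $\R^4$, so it is semisimple. It cannot have dimension $8$, since $\mathfrak{sl}_3$ has no irreducible representation of dimension $4$. So the identity component $S^\circ$ is either $\SL_4(\R)$ or the symplectic group of the $H$-invariant form
\begin{equation}\label{eq:form}
\langle f,g\rangle=3f_0g_3-f_1g_2+f_2g_1-3f_3g_0.
\end{equation}

It remains to show that the invariant probability measure $\mu$ on $S\Lambda$ is a Siegel measure. For $\SL_4(\R)$ this is Siegel's mean value theorem. In the symplectic case, $\Lambda$ is commensurable with a multiple of a self-dual lattice, so $S^\circ\Lambda$ and $\Sp_4(\R)/\Sp_4(\Z)$ have a common finite cover. On a Siegel set for $\Sp_4(\Z)$, with torus coordinates $a_1\gg a_2\gg1$, the number of lattice points in the unit ball is $O(a_1a_2)$ and the Haar density is $a_1^{-4}a_2^{-2}\,\mathrm d^\times a_1\,\mathrm d^\times a_2$. This number is therefore $\mu$-integrable. Since $S^\circ$ is transitive on $\R^4\setminus\{0\}$, the identity defining a Siegel measure holds up to a constant factor. Apply it to a ball of radius $R$, divide by $R^4$ and let $R\to\infty$. Dominated convergence shows that the factor is $1$.
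\end{proof}

The lattices with a short vector are handled on average over $d$.

\begin{lemma}\label{lem:short}
For $Y\geq1$, $Z\gg Y^{1/2}$ and $0<\eta\leq1$ we have
\[
\sum_{Y\leq d<2Y}\mu^2(d)\sum_{\ell:\ \lambda_1(\Lambda_\ell)\leq\eta\sqrt d}\Big(\frac{Z^4}{d^2}+\#\{f\in\Lambda_\ell:|f|\leq Z,\ \Disc f\neq0\}\Big)\ll\eta Z^4Y^\eps .
\]
\end{lemma}

\begin{proof}
Choose a shortest non-zero vector $u$ in each $\Lambda_\ell$. Consider first the pairs $(d,\ell)$ with $\Disc u\neq0$ and $|u|\asymp\eta'\sqrt Y$. Summing \eqref{eq:rho} over $u$ shows that there are $O(\eta'^4Y^{2+\eps})$ of them. By \eqref{eq:points} each contributes $O(\eta'^{-3}Z^4/Y^2)$. The sum over dyadic $\eta'\leq\eta$ is acceptable.

Now suppose that $\Disc u=0$. Then $u=l^2l'$ for integral linear forms $l,l'$ with $l$ primitive. Let $e$ be the greatest common divisor of $d$ and the content of $l'$. Then $e|l|^2\ll|u|\leq\eta\sqrt d$, and $\ell$ coincides with $l$ in $\P^1(\Z/(d/e)\Z)$. Given $d$ and $e$, there are $O(\eta\sqrt d/e)$ choices for $l$ and $O(e^{1+\eps})$ for $\ell\bmod e$. So there are $O(\eta Y^{3/2+\eps})$ pairs $(d,\ell)$, and it suffices to show that each contributes $O(Z^4/d^2)$.

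We may assume that $\Lambda_\ell$ contains some $f$ with $|f|\leq Z$ and $\Disc f\neq0$. The gradient of $f$ at a primitive zero of $l$ is non-zero and divisible by $d/e$. Hence $d/e\ll Z|l|^2$, which gives $d\ll Z\lambda_1(\Lambda_\ell)$. On the other hand, the form \eqref{eq:form} divided by $d$ is integral on $\Lambda_\ell$ and has determinant $81$ there. Mahler's transference theorem thus gives $\lambda_1\lambda_4\ll d$. We conclude that $\lambda_4\ll Z$, so the ball of radius $Z$ contains $O(Z^4/d^2)$ points of $\Lambda_\ell$.
\end{proof}

\subsection{Counting forms}
Let $V^{\rm irr}$ be the set of forms in $V$ that are irreducible over $\Q$, and let $\Gamma_f$ be the stabiliser of $f$. We use two standard bounds (see \cite{BST}). There are $O(X)$ classes of forms with $0<|\Disc f|\leq X$, and there are $O(Z^{3+\eps})$ reducible forms with $|f|\leq Z$. On summing over the content, we see that both bounds remain true when forms are weighted by $\ct(f)$.

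\begin{proposition}\label{prop:forms}
There are constants $\gamma^\pm>0$ with the following property. Let $W:V/NV\to[0,1]$ be invariant under $\Gamma$ and under $(\Z/N\Z)^\times$, and let $\overline W$ be its mean. For all intervals $I_d\subseteq\pm[X,2X]$ we have
\[
\sum_{\substack{d\leq2\sqrt X\\ \gcd(d,N)=1}}\mu^2(d)\Bigg|\sum_{\substack{f\in\Gamma\backslash V^{\rm irr}\\ \Disc f\in I_d}}\frac{W(f)\rho_d(f)}{\#\Gamma_f}-\gamma^\pm\overline W\bar\rho_d|I_d|\Bigg|\ll N^CX^{1-\delta}.
\]
\end{proposition}

\begin{proof}
Put $Z=X^{1/4}$ and $T=X^\sigma$, where $\sigma>0$ is a small absolute constant. The left-hand side is $O(X^{1+\eps})$ by \eqref{eq:rho}, so we may assume that $N\leq T^{1/100}$ and that $X$ is large.

\medskip\noindent\textbf{Step 1 (smoothing and unfolding).}
Bound the indicator function of $I_d/X$ above and below by smooth functions $\Phi\geq0$, supported in $\pm[1/2,4]$, with $\Phi^{(j)}\ll_jT^j$ and with integrals differing by $O(1/T)$. This changes the main terms by $O(X^{1+\eps}/T)$ in total, so it suffices to treat the smoothed sums.

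The group $H$ is transitive on $\{\Disc=\pm1\}\subset V\otimes\R$, with finite stabilisers. Fix a smooth compactly supported $\phi_0\geq0$ on this set with $\int_H\phi_0(hf)\,\mathrm dh=1$, and put
\[
\phi(f)=\Phi(\Disc f)\,\phi_0(f/|\Disc f|^{1/4}).
\]
By homogeneity $\int\phi=\gamma^\pm\int\Phi$ for a constant $\gamma^\pm>0$. By unfolding, the smoothed sum for the modulus $d$ equals
\[
\int_{H/\Gamma}\sum_{f\in V^{\rm irr}}W(f)\rho_d(f)\phi(hf/Z)\,\mathrm dh .
\]
We let $h$ run over the standard fundamental domain, in which $\{\|h\|>U\}$ has measure $O(U^{-2})$.

\medskip\noindent\textbf{Step 2 (passing to lattices).}
The value $W(f)$ depends only on the cyclic subgroup of $V/NV$ generated by $f$. M\"obius inversion on these subgroups gives $W=\sum_Lc_L\one_L$, where $NV\subseteq L\subseteq V$, the coefficients are $\Gamma$-invariant, and $\sum_L|c_L|\leq N^5$. Given $(h,L,\ell)$, let $\Lambda\in\cX$ be the rescaling of $h(L\cap\Lambda_\ell)$. Then
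\[
\sum_{f\in L\cap\Lambda_\ell}\phi(hf/Z)=F(\Lambda):=\sum_{v\in\Lambda}\phi(v/R),\qquad R^4=\frac{X}{[V:L]d^2}.
\]
Split this sum as $F^{\rm irr}+F^{\rm red}$ according to whether $f$ is irreducible. Note that $(1+R)^4\ll X/d^2$, and that the expected main term is $\sum_Lc_L\sum_\ell R^4\int\phi$.

By convolution with a fixed bump function on $\SL_4(\R)$, choose a smooth $\xi:\cX\to[0,1]$ with bounded derivatives, equal to $1$ where $\lambda_1\geq1/T$ and to $0$ where $\lambda_1<1/(4T)$. Then
\begin{equation}\label{eq:three}
F^{\rm irr}-R^4\!\int\!\phi=(1-\xi)\Big(F^{\rm irr}-R^4\!\int\!\phi\Big)-\xi F^{\rm red}+\xi\Big(F-R^4\!\int\!\phi\Big).
\end{equation}

\medskip\noindent\textbf{Step 3 (the cusp and the reducible forms).}
We bound the first two terms of \eqref{eq:three} in absolute value, for fixed $L$, summed over $d,\ell$ and integrated over $h$.

The condition $|hf|\ll Z$ confines $f$ to a box of volume $O(X)$ whose shortest side, up to a constant, corresponds to an outer coefficient of $f$. This coefficient is non-zero if $f$ is irreducible. So for each $c$ the box contains $O(X/c^4)$ irreducible forms of content $c$. By \eqref{eq:rho}, the range $\|h\|>U$ contributes $O(X^{1+\eps}U^{-2})$ to the first term. If $\|h\|\leq U$ and $\xi\neq1$, then $|f|\ll U^3Z$ and $\lambda_1(\Lambda_\ell)\ll U^3N\sqrt d/T$. By Lemma \ref{lem:short} this range contributes $O(X^{1+\eps}U^{15}N/T)$. We take $U=T^{1/17}$.

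In the second term, the range $\|h\|\leq T^2$ involves only reducible forms with $|f|\ll T^6Z$. By \eqref{eq:rho} it contributes $O(T^{18}X^{3/4+\eps})$. For $\|h\|>T^2$ we use $\xi F\ll T^3X/d^2$, from \eqref{eq:points}, and obtain $O(X^{1+\eps}/T)$.

After summing over $L$, the first two terms contribute $O(N^6X^{1+\eps}T^{-2/17})$, which is acceptable.

\medskip\noindent\textbf{Step 4 (equidistribution).}
Averaging the third term over $h$ and over a $\Gamma$-orbit of pairs $(L,\ell)$ amounts to integrating $F_1=\xi\cdot(F-R^4\int\phi)$ over a closed orbit $H\Lambda$. We claim that
\begin{equation}\label{eq:claim}
\int_{H\Lambda}F_1\ll\frac{X}{d^2T}.
\end{equation}
This gives a total contribution of $O(N^5X^{1+\eps}/T)$ and completes the proof.

Suppose first that $d\leq X^{1/2}T^{-12}$, so that $R\geq T^6/N$. A lattice in the support of $\xi$ has a basis of vectors of length $O(T^3)$, and $\nabla\phi\ll T$. Comparing the sum $F$ with the corresponding integral gives $F_1\ll R^3T^4\ll R^4/T$ pointwise.

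Suppose next that $d>X^{1/2}T^{-12}$, so that $R\leq T^6$. By \eqref{eq:points} we have $\mathcal S(F_1)\ll T^{O(1)}$, while $d/N^{16}\geq X^{1/4}$. If $\sigma$ is small enough, Lemma \ref{lem:equi} gives a Siegel measure $\mu$ with $\int_{H\Lambda}F_1=\int F_1\,\mathrm d\mu+O(1/T)$. Since $F-R^4\int\phi$ has $\mu$-integral zero, \eqref{eq:points} yields
\[
\int F_1\,\mathrm d\mu\ll(1+R)^4\int_{\lambda_1<1/T}\lambda_1^{-3}\,\mathrm d\mu\ll\frac{(1+R)^4}{T}.
\]
This proves \eqref{eq:claim}.
\end{proof}

\subsection{The proof of Theorem \ref{thm:level}}
We may assume that $0\leq\theta\leq1$. We may also restrict to $d$ prime to $q$, by fixing $\gcd(d,q)$ and absorbing divisibility by it into $\theta$. Extend $\theta$ to a function $\tilde\theta$ on $\Z/64q^2\Z$ that vanishes on the classes failing the congruence conditions for a fundamental discriminant at some $p\mid2q$. For an integer $k$ of the given sign with $|k|>1$, the expression
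\[
\tilde\theta(k)\sum_{r^2\mid k,\ \gcd(r,2q)=1}\mu(r)
\]
equals $\theta(k)$ if $k$ is a fundamental discriminant and vanishes otherwise. By class field theory and the Delone--Faddeev correspondence \cite{BST}, there are $h_3(D)-1$ classes in $\Gamma\backslash V^{\rm irr}$ of discriminant $D$. They are primitive and have trivial stabiliser. Hence
\[
\sum_{D\in I_d,\ d\mid D}(h_3(D)-1)\theta(D)=\sum_{\gcd(r,2q)=1}\mu(r)\sum_{\substack{f\in\Gamma\backslash V^{\rm irr}\\ \Disc f\in I_d,\ r^2\mid\Disc f}}\frac{\tilde\theta(\Disc f)\rho_d(f)}{\#\Gamma_f}.
\]

For square-free $r$ there are $O(X^{1+\eps}r^{-2+\eps})$ classes with $0<|\Disc f|\leq2X$ and $r^2\mid\Disc f$ \cite[Lem.~2.3]{KLST}. Apply this to $f/\ct(f)$ and use \eqref{eq:rho}. It follows that the terms with $r>Q$ contribute $O(X^{1+\eps}Q^{-1+\eps})$ after summing over $d$.

For $r\leq Q$ write $d=d_0d_1$ with $d_0=\gcd(d,r)$. Apply Proposition \ref{prop:forms} to the sum over $d_1$, with $N=64q^2r^2$ and with $W$ a constant multiple of $\tilde\theta(\Disc f)\one_{r^2\mid\Disc f}\,\rho_{d_0}(f)$. The function $\one_{r^2\mid\Disc f}\,\rho_d(f)$ has mean $O((rd)^\eps r^{-2}d_1^{-1})$, so the sum of the main terms can be extended to all $r$ at the cost of $O(X^{1+\eps}Q^{-1+\eps})$. Take $Q$ to be a small power of $X$. We obtain constants $c(d,\theta)$, independent of $X$ and $I_d$, such that
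\[
\sum_d\Big|\sum_{D\in I_d,\ d\mid D}(h_3(D)-1)\theta(D)-c(d,\theta)|I_d|\Big|\ll q^CX^{1-\delta}.
\]
The elementary square-free sieve likewise gives
\[
\sum_{D\in I_d,\ d\mid D}\theta(D)=c'(d,\theta)|I_d|+O\big(q^CX^\eps(X/d)^{1/2}\big),
\]
and these errors sum to $O(q^CX^{3/4+\eps})$. Finally, the mean of $h_3$ over the quadratic fields of a given sign that satisfy finitely many local conditions is $\fm^\pm$ \cite[Cor.~4]{BV}. Fixing $d,\theta$ and letting $X\to\infty$, we deduce that $c(d,\theta)=(\fm^\pm-1)c'(d,\theta)$. The theorem follows. \qed

\section{Averaging over the quadratic subfield}\label{sec:proof}

Fix the sign $\pm$. Put $\cL=\log B$ and $X_0=\cL^K$, where $K$ is a large constant depending on $G$. Let $S_D(Y)=\sum_{m\leq Y}a_D(m)$. The terms $y=0$ in Corollary \ref{cor:formula} give the following approximation to $\cN(D)$:
\begin{equation}\label{eq:model}
\cN_0(D)=w(D)\Big(\kappa_{\rm ur}(D)S_D\Big(\frac B{D_0}\Big)+\big(\kappa_{\rm all}(D)-\kappa_{\rm ur}(D)\big)S_D\Big(\frac B{2D_0}\Big)\Big).
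\end{equation}
We average $\cN_0(D)$ in \S\S\ref{ss:large}--\ref{ss:main}. As in the counts of soluble conics by Friedlander--Iwaniec \cite{FI} and Loughran--Rome--Sofos \cite[\S5]{LRS}, characters of large conductor are treated by a bilinear estimate and those of small conductor one at a time. The difference $\cN(D)-\cN_0(D)$ is bounded in \S\ref{ss:error}. We write $D\sim X$ for $X\leq\pm D<2X$.

\subsection{A bilinear estimate}\label{ss:large}

\begin{lemma}\label{lem:bilinear}
Fix $\sigma,r>0$ and put $j=\lceil3/\sigma\rceil$. Let $L\geq X^\sigma$, $|x_D|\leq h_3(D)\tau(D_0)$ and $|u_l|\leq\tau(l)^r$. Then, uniformly in $Y$,
\[
\sum_{D\sim X}\ \sum_{\substack{L<l\leq2L\\ D_0l\leq Y}}x_Du_l\chi_D(l)\ll_{\sigma,r}X^{1-1/(5j)}L(\log 2L)^{O_{\sigma,r}(1)}.
\]
\end{lemma}

\begin{proof}
The condition $D_0l\leq Y$ can be removed by separation of variables \cite[\S13.4]{IK}, at the cost of a logarithm. By the Davenport--Heilbronn theorem and the bound $h_3(D)\ll|D|^{1/2+\eps}$, we have $\sum|x_D|\ll X^{1+\eps}$ and $\sum|x_D|^2\ll X^{3/2+\eps}$. H\"older's inequality bounds the $j$th power of the sum by
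\[
X^{j-1+\eps}\sum_D|x_D|\Big|\sum_lu_l\chi_D(l)\Big|^j=X^{j-1+\eps}\sum_{k\leq(2L)^j}u'_k\sum_Dx'_D\chi_D(k),
\]
where $|x'_D|=|x_D|$ and $|u'_k|\leq\tau(k)^{O_{\sigma,r}(1)}$. For $D\neq D'$ the character $\chi_D\chi_{D'}$ is non-principal, of modulus at most $4X^2$. Since $L^j\geq X^3$, it follows that
\[
\sum_{k\leq(2L)^j}\Big|\sum_Dx'_D\chi_D(k)\Big|^2\ll L^jX^{3/2+\eps}+X^{4+\eps}\ll L^jX^{3/2+\eps}.
\]
By Cauchy's inequality the $j$th power is $\ll X^{j-1/4+\eps}L^j(\log2L)^{O_{\sigma,r}(1)}$.
\end{proof}

\subsection{The main term in Theorem \ref{thm:main}}\label{ss:main}

\begin{proposition}\label{prop:main}
If $K$ is large enough, then
\[
\sum_{\pm D\geq X_0}(h_3(D)-\fm^\pm)\cN_0(D)\ll B\qquad\text{and}\qquad\sum_{\pm D\geq X_0}\cN_0(D)\asymp B\cL^b .
\]
\end{proposition}

\begin{proof}
Let $\theta$ have level $1$, and let $g(D)$ be either $h_3(D)-\fm^\pm$ or $1$. By \eqref{eq:model} we must study the sums
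\[
\Sigma_g(X)=\sum_{D\sim X}g(D)\theta(D)w(D)S_D(B/D_0),\qquad X_0\leq X\leq8B,
\]
and the same sums with $B/2$ in place of $B$. Extend $\alpha$ and $\beta$ multiplicatively. By \eqref{eq:alphabeta}, for every odd prime $p$ we have $a_D(p)=\alpha(p)-\alpha(p)\one_{p\mid D}+\beta(p)\chi_D(p)$. Therefore
\begin{equation}\label{eq:expand}
\Sigma_g(X)=\sum_{kel\leq8B/X}\mu^2(2kel)\alpha(k)\mu(e)\alpha(e)\beta(l)\sum_{\substack{D\sim X,\ e\mid D\\ D_0\leq B/(kel)}}g(D)\theta(D)w(D)\chi_D(l).
\end{equation}
Let $\sigma>0$ be small. We call a contribution \emph{negligible} if it is $O(BX^{-\delta}\cL^C)$, with $\delta,C$ independent of $K$. The terms with $e>X^\sigma$ are negligible, being at most
\[
B\cL^C\sum_{D\sim X}\frac{h_3(D)\tau(D_0)}{D_0}\sum_{e\mid D_0,\ e>X^\sigma}\frac1e\ll B\cL^CX^{-\sigma+\eps}.
\]

\emph{Large conductors.} For $l>X^\sigma$, split $l$ into ranges $(L,2L]$ and apply Lemma \ref{lem:bilinear} for each $k,e$. As $ke\ll B/(XL)$, the sum of $\alpha(k)\alpha(e)$ is $O(B\cL^C/(XL))$. So these terms are negligible.

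\emph{Small conductors.} Let $e,l\leq X^\sigma$. Once the power of $2$ dividing $D$ is fixed, the inner sum in \eqref{eq:expand} runs over an interval. The function $\theta(D)\one_{e\mid D}\chi_D(l)$ has level $el$. If $g=h_3-\fm^\pm$, then the inner sum is $O((el)^CX^{1-\delta})$ by Corollary \ref{cor:weighted}.

The same bound holds if $g=1$ and $l>1$. Indeed, write $w=w_\psi$ and expand $\theta$ in characters of $D_0$ modulo $8$. The Dirichlet series in the variable $D_0/e$ that arise have the form $L(s,\chi)L(s,\chi\psi)E(s)$. Here $\chi$ and $\chi\psi$ are non-principal modulo $8l$, and the Euler product $E(s)$ converges absolutely and is $O((el)^\eps)$ for $\operatorname{Re}s\geq3/4$. The bound follows from Perron's formula and the convexity estimate. In both cases, summing over $k,e,l$ gives a negligible total when $\sigma$ is small.

For large $K$ the negligible terms sum to $O(B)$ over dyadic $X\geq X_0$. This proves the first assertion. For $g=1$ only the terms $l=1$ remain, and they sum to
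\[
\sum_{\pm D\geq X_0}\theta(D)w(D)\sum_{m\leq B/D_0}\mu^2(2D_0m)\alpha(m).
\]
Removing the condition $|D|\geq X_0$ costs $O(B\cL^{n-1}(\log\cL)^2)$, which is $o(B\cL^b)$. The multiplicative function with value $1+\psi(p)+\alpha(p)$ at $p$ has mean $b+1$ on the primes, so the Selberg--Delange method gives the upper bound $O(B\cL^b)$.

For the lower bound keep only odd $D$, on which $\kappa_{\rm ur}\gg1$, and detect the condition $D_0\equiv\pm1\bmod4$ by $(1\pm\chi_{-4}(D_0))/2$. The untwisted sum is $\asymp B\cL^b$. If $G$ is cyclic, then the sign is $+$ and the twisted sum equals the untwisted one. Otherwise the twisted function has mean $n$ on the primes and contributes $O(B\cL^{n-1})$.
\end{proof}

\subsection{The error term in Theorem \ref{thm:main}}\label{ss:error}
We need the following estimate of Koymans--Pagano--Sofos: for each fixed integer $r\geq0$,
\begin{equation}\label{eq:KPS}
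\sum_{|D|\leq X}h_3(D)\tau(D_0)2^{r\rk_4(D)}\ll_rX\log X .
\end{equation}
This is the bound established in the proof of \cite[Thm.~1.2]{KPS}, where the summand serves as a majorant for the $3\cdot2^{r+1}$-torsion. We also use the bound $h_3(D)\ll|D|^{1/3+\eps}$ of Ellenberg--Venkatesh \cite{EV}.

Fix a small $\eps_0>0$. Call an odd square-free integer $1<d\leq B$ \emph{bad} if
\[
\Big|\sum_{p\leq Y}\frac{\psi(p)}p\Big(\frac pd\Big)\Big|>\eps_0\log\cL
\]
for some $Y$ and some character $\psi$ modulo $2^{n+2}$. Call a discriminant with $1<D_0\leq B$ \emph{irregular} if it has a bad divisor, and \emph{regular} otherwise.

\begin{lemma}\label{lem:irregular}
Let $B$ be large. Every $D$ with $1<D_0\leq X_0$ is regular. For $X_0\leq X\leq8B$ we have
\[
\sum_{D\sim X\text{ \rm irregular}}h_3(D)z(D)\ll X\cL^CX_0^{-\delta},
\]
where $C$ and $\delta$ are independent of $K$.
\end{lemma}

\begin{proof}
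By the Siegel--Walfisz theorem, the primes $p>\exp(d^\eps)$ contribute $O_\eps(1)$ to the sum above. The whole sum is therefore at most $\eps\log d+O_\eps(1)$ in absolute value. Taking $\eps<\eps_0/K$ shows that no $d\leq X_0$ is bad.

Let $X_0\leq Z\leq B$. By the zero density theorem \cite[Thm.~12.2]{Mon}, for all but $O(Z^{1/10})$ values of $d\leq Z$ the relevant $L$-functions have no zero with $\operatorname{Re}s\geq199/200$ and $|\operatorname{Im}s|\leq Z$. For these $d$ the primes $(\log Z)^{1000}<p\leq\exp(Z^{1/4})$ contribute $O(1)$ by the explicit formula. The larger primes contribute $O(1)$ by Siegel--Walfisz, and the smaller ones at most $\log\log\log Z+O(1)$. Hence there are $O(Z^{1/10})$ bad $d\leq Z$.

By Theorem \ref{thm:level}, the sum of $h_3(D)$ over the $D\sim X$ with a bad divisor $d\leq\sqrt X$ is
\[
\ll X^{1-\delta}+X\sum_{d\text{ bad}}\frac1d\ll XX_0^{-\delta}.
\]
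There are $O(X^{11/20})$ discriminants with a larger bad divisor, and by \cite{EV} they contribute $O(X^{9/10})$.

Finally, $z(D)\ll\tau(D_0)^{n+1}$. The product $d$ of the smaller half of the primes dividing $D_0$, rounded down in number, satisfies $d\leq\sqrt{D_0}$ and $\tau(D_0)\leq2\tau(d)^2$. Theorem \ref{thm:level} therefore gives $\sum_{D\sim X}h_3(D)z(D)^2\ll X\cL^C$. We conclude by Cauchy's inequality.
\end{proof}

\begin{lemma}\label{lem:regular}
Let $D$ be regular. Let $a$ be a multiplicative function, supported on square-free integers, with $0\leq a(p)\leq a_D(p)$. For $Y\geq1$ we have
\[
\sum_{m\leq Y}a(m)\ll\cL^{C\eps_0}Y(\log2Y)^{n-1}.
\]
If $a(p)\leq a_D(p)-1$ on $\cP(D,d)$ for some $d\mid D_0$ with $1\leq d<D_0$, then the exponent $n-1$ may be replaced by $n-1-c$, where $c=2^{-n-3}$.
\end{lemma}

\begin{proof}
By \cite[Ch.~III.3]{Ten} the sum is $\ll Y(\log2Y)^{-1}\exp(\sum_{p\leq Y}a(p)/p)$. For odd $p$ we have $a_D(p)\leq\alpha(p)+\beta(p)\chi_D(p)$, and the second term is a bounded linear combination of the functions $\psi(p)(p/D_0)$. Since $D_0$ is not bad, the first claim follows.

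For the second, expand the indicator function of $\cP(D,d)$ on the primes $p\nmid D$ in terms of the functions $\psi(p)(p/d')$, with $d'\in\{1,d,D_0/d,D_0\}$. None of these $d'$ is bad, the principal character has coefficient at least $c$, and $\sum_{p\mid D}1/p\ll\log\log\cL$. Hence the sum of $1/p$ over the primes $p\leq Y$ in $\cP(D,d)$ is at least $c\log\log2Y-O(\eps_0\log\cL)$.
\end{proof}

\begin{proposition}\label{prop:error}
If $K$ is large enough, then there exists $\delta>0$ such that
\[
\sum_{\substack{0<\pm D<X_0\\ D_0>1}}h_3(D)\cN(D)+\sum_{\pm D\geq X_0}h_3(D)|\cN(D)-\cN_0(D)|\ll B\cL^{b-\delta}.
\]
\end{proposition}

\begin{proof}
By \eqref{eq:crude} and \eqref{eq:model}, both $\cN(D)$ and $\cN_0(D)$ are $O(z(D)S_D(B/D_0))$. All $D$ in the first sum are regular. By Lemma \ref{lem:regular} and \eqref{eq:KPS}, that sum is $O(B\cL^{n-1+C\eps_0}(\log\cL)^2)$, which is acceptable as $b\geq n$.

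If $G$ is cyclic, then the second sum vanishes by Corollary \ref{cor:formula} and Proposition \ref{prop:Y}(3). So let $G$ be non-cyclic, in which case $b=n+1$. We distinguish three kinds of $D$.

For irregular $D$ we use $S_D(B/D_0)\ll B\cL^C/D_0$. By Lemma \ref{lem:irregular} they contribute $O(B)$ when $K$ is large.

If $D$ is exceptional, then $\tau(D_0)=w_\psi(D)$ for some non-principal $\psi$ modulo $8$. For such $\psi$ we have $\sum_{D\sim X}w_\psi(D)\ll X$, so Corollary \ref{cor:weighted} gives $\sum_{D\sim X}h_3(D)w_\psi(D)\ll X$. By Cauchy's inequality and \eqref{eq:KPS} with $r=2n$,
\[
\sum_{D\sim X\text{ exceptional}}h_3(D)z(D)\ll X(\log X)^{1/2}.
\]
By Lemma \ref{lem:regular}, the regular exceptional $D$ thus contribute $O(B\cL^{n+1/2+C\eps_0})$.

Finally let $D$ be regular and not exceptional. By Corollary \ref{cor:formula}, the difference $\cN(D)-\cN_0(D)$ comes from the degenerate lifts and from the terms $y\neq0$. The latter occur only for $n\geq2$. For each such $y$, Proposition \ref{prop:Y}(2) gives a set $\cP(D,d)$ on which
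\[
|a(y,p)|=1\leq2^n-2=a_D(p)-1.
\]
Together with Proposition \ref{prop:Y}(1) and Lemmas \ref{lem:degenerate} and \ref{lem:regular}, this shows that
\[
\cN(D)-\cN_0(D)\ll\cL^{C\eps_0}z(D)\frac B{D_0}\Big(\log\frac{2B}{D_0}\Big)^{n-1-c}.
\]
Multiply by $h_3(D)$ and sum over dyadic ranges using \eqref{eq:KPS}. As $0<c<1$, the total is $O(B\cL^{n+1-c+C\eps_0})$. It remains to take $\eps_0$ small.
\end{proof}

\subsection{Final steps in the proof of Theorem \ref{thm:main}}
Since $h_3\geq1$, Propositions \ref{prop:main} and \ref{prop:error} give
\[
\sum_{\pm D>0,\ D_0>1}\cN(D)\asymp B\cL^b,\qquad\sum_{\pm D>0,\ D_0>1}(h_3(D)-\fm^\pm)\cN(D)\ll B\cL^{b-\delta}.
\]
The only discriminants omitted are $8$, $-4$ and $-8$. By Lemma \ref{lem:cyclotomic} the first contributes $O(B\cL^{b-1})$, and so do the other two when $\#G\leq8$. This proves Theorem \ref{thm:main}. \qed

\subsection{The proofs of Theorems \ref{thm:C4} and \ref{thm:false}}
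A cyclic quartic field has a unique quadratic subfield, which is real, and it arises from exactly two surjections $G_\Q\to\Z/4\Z$. So Theorem \ref{thm:C4} is the case $G=\Z/4\Z$ of Theorem \ref{thm:main}.

Now let $G$ be dihedral or semidihedral with $n\geq3$. By Lemma \ref{lem:cyclotomic} we have $\cN(-4)\asymp B\cL^{2n-2}$ and $\cN(-8)=o(\cN(-4))$. Both $\Q(i)$ and $\Q(\sqrt{-2})$ have class number $1$. By Theorem \ref{thm:main}, the mean of $h_3(k_\varphi)$ on $\cF^-(B)$ is therefore
\[
\frac{2\,\#\cF^-_*(B)+\cN(-4)}{\#\cF^-_*(B)+\cN(-4)}+o(1),\qquad\text{where }\ \#\cF^-_*(B)\asymp B\cL^{n+1}.
\]
If $n=3$ then $2n-2=n+1$, so this ratio is bounded away from $2$. If $n\geq4$ then $2n-2>n+1$, so $\cN(-4)\sim\#\cF^-(B)$ and the ratio tends to $1$. \qed

\end{document}
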